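\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal K}\newcommand{\Q}{\mathcal Q}\newcommand{\PP}{\mathcal P}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\begin{document}

\title[Lorentzian Strichartz estimates]{Sharp Strichartz estimates for Lorentzian Schr\"odinger operators on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Strichartz constant for the Schr\"odinger equation with a Lorentzian symbol is determined, up to an $\e$-loss, on every flat torus of dimension $d\ge2$, for all times $T\ge1$ and $2\le p\le\frac{2(d+2)}d$. On almost every torus we obtain the sharp unit-time estimate for every $p$. In this signature, which covers all nondegenerate indefinite forms in three variables, this answers a question of Bourgain and Demeter. The main obstacle is that $\ell^2$ decoupling into a fixed family of flat sets fails in higher dimensions. We replace it by a testing theorem: the $L^2\to L^p$ norm of a multiplier supported near the paraboloid is controlled by the norms of its flat pieces. The proof combines the Bourgain--Guth method with a counting lemma for null hyperplanes.
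\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and the main result}

For a real quadratic form $Q$ on $\R^d$, a finite set $\Lambda\subset\Z^d$ and $T\ge1$, let $S_p(\Lambda,T)$ be the best constant in
\begin{equation}\label{str}
\Bigl(\frac1T\int_0^T\!\!\int_{\T^d}\Bigl|\sum_{k\in\Lambda}a_k\,e\bigl(k\cdot x+tQ(k)\bigr)\Bigr|^pdx\,dt\Bigr)^{1/p}\le S_p(\Lambda,T)\|a\|_{\ell^2},
\end{equation}
where $e(s)=e^{2\pi is}$. The sum solves the Schr\"odinger equation with symbol $Q$, and a linear change of variables puts any flat torus in this form. For $\Lambda_N=\Z^d\cap[-N,N]^d$ we write $S_p(N,T)$. Throughout,
$$\gamma=\frac12-\frac1p,\qquad \sigma=\max\Bigl\{0,\ \frac d2-\frac{d+2}p\Bigr\}.$$

We begin with what is known. The problem goes back to Bourgain \cite{B}. For definite $Q$, Bourgain and Demeter \cite{BD1} proved $S_p(N,1)\lesssim N^{\sigma+\e}$, and Deng, Germain and Guth \cite{DGG} studied long times on generic tori. For indefinite $Q$, the square two-dimensional torus was treated in \cite{GT,W}. For a form with $\iota$ eigenvalues of the less frequent sign, Bourgain and Demeter \cite{BD2} proved
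\begin{equation}\label{bd}
S_p(N,1)\lesssim_\e N^\e\bigl(N^\sigma+N^{\iota\gamma}\bigr).
\end{equation}
The second term is attained on the square torus, by frequencies in a null subspace. They observed that this example disappears for irrational forms, and left open whether \eqref{bd} can then be improved.

For $d=2$, Guth, Maldague and Oh \cite{GMO} proved an $\ell^2$ decoupling into overlapping flat rectangles. They deduced bounds with only an $\e$-loss on irrational tori for $p\le4$ and $T\ge N$. Demeter and Wu \cite{DW} gave another proof of this decoupling for the hyperbolic paraboloid. It is also shown in \cite{GMO} that no such family of rectangles exists in higher dimensions. For $d\ge3$ we know of no earlier improvement of \eqref{bd} on generic tori.

Let $\Q_d$ be the set of forms with $|Q(\xi)|\le|\xi|^2$ and at most one negative eigenvalue. We call $Q$ \emph{Lorentzian} if its signature is $(d-1,1)$. A set $F\subset\R^d$ is \emph{$h$-flat} if
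$$|Q(\xi-\eta)|\le h\qquad\text{for all }\xi,\eta\in F.$$
Let $A(\Lambda,T)$ be the largest cardinality of a $T^{-1}$-flat subset of $\Lambda$, and put $A(N,T)=A(\Lambda_N,T)$.

\begin{thm}\label{thm1}
Let $d\ge2$, $2\le p\le\frac{2(d+2)}d$ and $\e>0$. For all $Q\in\Q_d$, $N,T\ge1$ and $\Lambda\subset\Lambda_N$,
$$S_p(\Lambda,T)\lesssim_\e (NT)^\e A(\Lambda,T)^\gamma,\qquad S_p(N,T)\gtrsim A(N,T)^\gamma .$$
The constants do not depend on $Q$.
\end{thm}

In the next statement, $X\approx Y$ means that $X/Y$ and $Y/X$ are at most $C_{Q,p,\e}(NT)^\e$ for every $\e>0$.

\begin{thm}\label{thm2}
Let $d\ge2$. For Lebesgue almost every Lorentzian $Q\in\Q_d$,
\begin{align}
S_p(N,1)&\approx N^\sigma+N^{\frac{d-2}d\gamma}, && 2\le p\le\infty,\label{gen1}\\
S_p(N,T)&\approx 1+\bigl(N^{d-2}/T\bigr)^{\gamma/d}, && 2\le p\le\tfrac{2(d+2)}d,\quad T\ge1.\label{gen2}
\end{align}
The upper bounds also hold for almost every diagonal Lorentzian form.
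\end{thm}

\begin{rem}
For $d=3$ and $p=\frac{10}3$, the generic unit-time constant is $N^{1/15}$, while \eqref{bd} gives $N^{1/5}$. For $Q=k_1^2+\dots+k_{d-1}^2-k_d^2$, the $\frac12$-flat subsets of $\Z^d$ lie on null lines. So Theorem \ref{thm1} bounds $S_p(\Lambda,1)$ in terms of the largest number of points of $\Lambda$ on one null line.
\end{rem}

Both theorems follow from a result about multipliers. For $l\ge0$ put
$$\mathcal N_\delta=\{(\xi,\lambda,\zeta)\in\R^d\times\R\times\R^l:\ |\xi|\le1,\ |\lambda-Q(\xi)|\le\delta\}.$$
The variables $\zeta$ serve only for an induction on the dimension. Given a bounded measurable function $m$ with compact support and a Borel set $F\subset\R^d$, define
$$\K(F)=\bigl\|(m\mathbf 1_{\{\xi\in F\}})(D)\bigr\|_{L^2\to L^p}.$$

\begin{thm}\label{thm3}
Let $d\ge2$, $2\le p\le\frac{2(d+1)}{d-1}$, $Q\in\Q_d$ and $0<\delta\le1$. If $m$ is supported in $\mathcal N_\delta$, then
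\begin{equation}\label{test}
\K(\R^d)\le C_{d,p,\e}\,\delta^{-\e}\sup_{r\ge\delta^{1/2}}\ \sup_F\ r^{-\sigma}\K(F),
\end{equation}
where $F$ runs over the $\delta$-flat sets of diameter at most $r$.
\end{thm}

For $p\le\frac{2(d+2)}d$ we have $\sigma=0$, so the right side of \eqref{test} is just the largest norm of a flat piece. For $d=2$ and $p\le4$ this can be read off from \cite{GMO}.

\begin{rem}
We do not treat forms with at least two eigenvalues of each sign, because Lemma \ref{count} uses that distinct null directions are never $Q$-orthogonal. Nor do we determine $S_p(N,T)$ for large $T$ when $p>\frac{2(d+2)}d$.
\end{rem}

The proof uses the method of Bourgain and Guth \cite{BG}, in the form in which Miao, Yang and Zheng \cite[Section 5]{MYZ} rebuilt it for fractional Schr\"odinger operators. On each ball one looks at the frequency cubes that contribute most. Either they are transversal, and a multilinear estimate applies, or they cluster near a point or near a lower-dimensional subspace. One then rescales and repeats. In \cite{MYZ} the lower-dimensional term is controlled by the convexity of the symbol along lines. In our setting this step fails exactly when the subspace is close to a null hyperplane. For $d\ge3$ there is a continuum of null directions, and different balls may use different ones.

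The new ingredient is to let the decomposition depend on the function. We remove, one at a time, the sets of cubes that are too rich in parallel null lines. Any further null hyperplane is either close to one already used, or transversal to its lines. In the first case we fall back on a thin slab, which has lower dimension. In the second case a double count, in the spirit of C\'ordoba's Kakeya argument \cite{Co}, shows that trivial decoupling along the lines costs no more than we can afford. For the transversal terms we use the multiscale inequality of Bourgain and Demeter \cite{BD1,BD3}, and we include a proof of the version we need.

Section 2 contains the notation, a first reduction and the two main lemmas. Section 3 derives the theorems from them. Lemma \ref{null} is proved in Section 4 and Lemma \ref{BG} in Section 5.

\section{Preliminaries}

\subsection{Notations}\ \\
$\diamond$ Implicit constants may depend on $d$, $p$ and $\e$, where $0<\e<1$. In an exponent, $C$ depends only on $d$.\\
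$\diamond$ $Q(\xi,\eta)$ is the bilinear form of $Q$. For an affine subspace $V$, $Q|_V$ is the restriction of $Q$ to the directions of $V$. Its eigenvalues refer to the Euclidean metric.\\
$\diamond$ For dyadic $\rho$, $\PP_\rho$ is the set of half-open dyadic cubes of side $\rho$ that meet the closed unit ball of $\R^d$. We identify a set of cubes with its union.\\
$\diamond$ The variables dual to $(\xi,\lambda,\zeta)$ are $(x,t,y)$. The \emph{spectrum} of a function is the closed projection of its Fourier support to the $(\xi,\lambda)$ variables.

The quantity $\K$ is monotone in the set, and $\K(\bigcup F_i)^2\le\sum\K(F_i)^2$. An affine change of the frequency variables multiplies all the numbers $\K(F)$ by one common factor.

\subsection{Flat sets and three known inequalities}

\begin{lem}\label{john}
Let $F$ be $h$-flat with $\diam F\le r$, and let its affine hull have dimension $j\ge1$. Then $\conv F$ is $2h$-flat. It is contained in the image of the unit ball of $\R^j$ under an injective affine map $\Phi(z)=\xi_0+Lz$ with
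$$\|L\|\le dr,\qquad |Q(Lz)|\le d^2h|z|^2 .$$
For $0<\eta<1$, $F$ is a union of $O(\eta^{-d/2})$ sets that are $\eta h$-flat.
\end{lem}

\begin{proof}
The first claim follows from
$$2Q(a-b,c-c')=Q(a-c')+Q(b-c)-Q(a-c)-Q(b-c').$$
John's theorem gives $\Phi$ such that the closed convex hull lies between the images of the balls of radii $1/d$ and $1$. For $|z|=1$, the vector $2Lz/d$ is then a difference of two points of this hull, which gives both bounds. For the last claim, cut the unit ball into cubes of diameter $\eta^{1/2}/d$.
\end{proof}

We use the following three inequalities. The first two extend, by Fubini's and Minkowski's theorems, to functions of additional variables.

\smallskip\noindent\emph{Decoupling} \cite{BD1}. Let $n\ge1$, $2\le p\le\frac{2(n+2)}n$, and let $v_\alpha$ be $\rho$-separated points in a bounded subset of $\R^n$. If $F_\alpha$ has Fourier support in $\{|v-v_\alpha|\lesssim\rho,\ |\lambda-|v|^2|\lesssim\rho^2\}$, then
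\begin{equation}\label{dec}
\Bigl\|\sum F_\alpha\Bigr\|_p\lesssim_\e\rho^{-\e}\Bigl(\sum\|F_\alpha\|_p^2\Bigr)^{1/2}.
\end{equation}

\noindent\emph{Trivial decoupling.} If $F_\tau$ has Fourier support in $3\tau$, for $n$ distinct cubes $\tau\in\PP_\rho$, then interpolation between $p=2$ and $p=\infty$ gives
\begin{equation}\label{triv}
\Bigl\|\sum F_\tau\Bigr\|_p\lesssim n^{2\gamma}\Bigl(\sum\|F_\tau\|_p^p\Bigr)^{1/p}.
\end{equation}

\noindent\emph{Multilinear Kakeya} \cite{BCT,G}. Let $\mathbb T_0,\dots,\mathbb T_k$ be finite families of tubes of radius $r$ in $\R^{k+1}$. Suppose that any $k+1$ unit directions, one from each family, have determinant at least $\kappa$ in modulus. Then, for weights $c_{\mathcal T}\ge0$,
\begin{equation}\label{kak}
\int\prod_{i=0}^k\Bigl(\sum_{\mathcal T\in\mathbb T_i}c_{\mathcal T}\mathbf 1_{\mathcal T}\Bigr)^{1/k}\lesssim\kappa^{-1/k}r^{k+1}\prod_{i=0}^k\Bigl(\sum_{\mathcal T\in\mathbb T_i}c_{\mathcal T}\Bigr)^{1/k}.
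\end{equation}

\subsection{A primary reduction of the problem}

We prove Theorem \ref{thm3} by induction on $d$. For $d=1$ and $p\le6$, \eqref{test} follows from \eqref{dec}, applied to intervals of length $(\delta/|a|)^{1/2}$ when $Q=a\xi^2$ and $|a|>\delta$. It is trivial when $|a|\le\delta$.

From now on $d\ge2$ and $p\le\frac{2(d+1)}{d-1}$, and we assume \eqref{test} in dimension $d-1$. For these $p$, the exponent $\sigma$ of every dimension below $d$ is zero.

We say that $m$ satisfies $(\mathrm H_\delta)$ if it is supported in $\mathcal N_\delta$ and
$$\K(F)\le r^\sigma h^\e\qquad\text{whenever $F$ is $h$-flat, }\ \diam F\le r,\ \ \delta\le h\le r^2 .$$
This implies $\K(\R^d)\lesssim1$. The point is that much more is true.

\begin{prop}\label{gain}
For every $c>0$ there is $\delta_0=\delta_0(d,p,\e,c)\in(0,1)$ such that, for all $Q\in\Q_d$, the condition $(\mathrm H_{\delta_0})$ implies $\K(\R^d)\le c$.
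\end{prop}

\begin{proof}[Proposition \ref{gain} implies Theorem \ref{thm3}]
Take $c=\frac12d^{-\sigma-2\e}$. Let $\mathcal S$ be the double supremum in \eqref{test}. Let $\K^*$ be the supremum of $\K(F)/(r^\sigma h^\e)$ over all triples $(F,r,h)$ with $F$ $h$-flat, $\diam F\le r$ and $\delta\le h\le r^2$. It is finite. Fix such a triple, where we may assume that $F$ has positive measure.

If $h<\delta/\delta_0$, then $F$ is a union of $O(1)$ sets that are $\delta$-flat. Hence
$$\K(F)\lesssim r^\sigma\mathcal S\le\delta^{-\e}\mathcal S\,r^\sigma h^\e .$$

If $h\ge\delta/\delta_0$, take $\Phi$ from Lemma \ref{john} and substitute
$$\xi=\Phi(\xi'),\qquad\lambda=Q(\xi_0)+2Q(\xi_0,L\xi')+d^2h\lambda'.$$
Then $m\mathbf 1_F$ is supported in the set $\mathcal N_{\delta_0}$ of the form $Q'=(d^2h)^{-1}Q\circ L\in\Q_d$. Suppose that $F'$ is $h'$-flat for $Q'$, with $\diam F'\le r'$ and $\delta_0\le h'\le r'^2$. Then $(\Phi(F'),\,drr',\,d^2hh')$ is again one of our triples, so
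$$\K(F\cap\Phi(F'))\le d^{\sigma+2\e}\K^*r^\sigma h^\e\cdot r'^\sigma h'^\e .$$
By Proposition \ref{gain}, $\K(F)\le\frac12\K^*r^\sigma h^\e$.

The two cases give $\K^*\lesssim\delta^{-\e}\mathcal S$. Apply this to the unit ball, with $r=2$ and $h=4$.
\end{proof}

The hypothesis in dimension $d-1$ enters only through the next lemma.

\begin{lem}\label{slab}
Assume $(\mathrm H_\delta)$ and let $\delta\le\theta\le1$. Then $\K(F)\lesssim\theta^{\e/2}$ if $F$ lies in a slab of width $O(\theta)$. The same holds for $F=\R^d$ if $Q$ has an eigenvalue of modulus at most $\theta$.
\end{lem}

\begin{proof}
We may assume that $\theta$ is small and that $F$ lies in the unit ball. Let $v$ be the unit normal of the slab, or the unit eigenvector, and let $\pi$ be the orthogonal projection onto $v^\perp$. We have
$$Q(\xi)=Q(\pi\xi)+2(\xi\cdot v)Q(\pi\xi,v)+(\xi\cdot v)^2Q(v).$$
In both cases it follows that $Q(\xi)-Q(\pi\xi)$ is within $O(\theta)$ of an affine function on $F$. It also follows that $Q(\xi-\eta)=Q(\pi\xi-\pi\eta)+O(\theta)$ for $\xi,\eta\in F$.

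After a shear in $\lambda$, apply \eqref{test} to $Q|_{v^\perp}\in\Q_{d-1}$, with thickness $O(\theta)$ and with $\xi\cdot v$ as an additional variable. This bounds $\K(F)$ by $O(\theta^{-\e/2})$ times the largest $\K(F')$, where $F'\subset F$ is $O(\theta)$-flat for $Q$. By $(\mathrm H_\delta)$, $\K(F')\lesssim\theta^\e$.
\end{proof}

\subsection{Localizations and the Bourgain--Guth inequality}\label{loc}

In this subsection and in Sections 4 and 5, we assume $(\mathrm H_\delta)$ and
\begin{equation}\label{Q0}
Q(\xi)=|\xi'|^2\pm\xi_d^2,\qquad\xi=(\xi',\xi_d).
\end{equation}
With the minus sign, the \emph{null hyperplanes} are
$$V(u,b)=\{\xi:\ Q(\xi,(u,1))=b\},\qquad u\in S^{d-2},\ b\in\R .$$
With the plus sign there are none.

Fix $g$ with $\|g\|_2=1$, and put
$$f_F=(m\mathbf 1_F)(D)g,\qquad f=f_{\R^d},\qquad\nu(F)=\int_{\{\xi\in F\}}|\widehat g|^2 .$$
Then $\|f_F\|_p\le\K(F)\nu(F)^{1/2}$. In particular,
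\begin{equation}\label{cube}
\|f_\tau\|_p\lesssim\rho^{\sigma+2\e}\nu(\tau)^{1/2}\qquad(\tau\in\PP_\rho,\ \rho^2\ge\delta).
\end{equation}
The following notion records the choice of a subspace on each ball.

\begin{defin}
Let $R\ge1$. An \emph{$R$-localization} is a countable family of affine subspaces $V_\omega\subset\R^d$ and linear maps $T_\omega$, from the span of the functions $f_F$ into $L^p$, such that for every $G$ in this span:
\begin{enumerate}
\item[(a)] $\sum_\omega\|T_\omega G\|_p^p\le\|G\|_p^p$;
\item[(b)] the spectrum of $T_\omega G$ lies within $1/R$ of that of $G$;
\item[(c)] $\dist(\xi,V_\omega)\le1/R$ on the spectrum of $T_\omega G$.
\end{enumerate}
Let $M_k(R)$ be the supremum of $(\sum_\omega\|T_\omega f\|_p^p)^{1/p}$ over the $R$-localizations in which every $V_\omega$ has dimension $k$. Let $M_*(R)$ be the supremum over those in which every $V_\omega$ is a null hyperplane.
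\end{defin}

These quantities are nonincreasing in $R$, and are at most $\|f\|_p\lesssim1$. The identity map shows that $M_d(R)=\|f\|_p$. By Minkowski's inequality, (a) and \eqref{cube},
\begin{equation}\label{cubes}
\Bigl(\sum_\omega\Bigl(\sum_{\tau\in\PP_\rho}\|T_\omega f_\tau\|_p^2\Bigr)^{p/2}\Bigr)^{1/p}\lesssim\rho^{\sigma+2\e}\qquad(\rho^2\ge\delta).
\end{equation}

\begin{lem}[Bourgain--Guth inequality]\label{BG}
There is $\beta=\beta(d,\e)\in(0,1)$ such that, for $1\le k\le d$ and $1\le R\le1/\delta$,
$$M_k(R)\lesssim R^{-\beta\e}+M_{k-1}(R^\beta)+M_*(R^\beta).$$
\end{lem}

\begin{lem}\label{null}
For $1\le R\le1/\delta$ we have $M_*(R)\lesssim R^{-\e^2/10}$.
\end{lem}

\section{Proof of the main result}

\subsection{The proof of Proposition \ref{gain}}

First let $Q$ be as in \eqref{Q0}. If $V_\omega$ is a point and $\rho\simeq R^{-1/2}$, then $T_\omega f_\tau\ne0$ for only $O(1)$ cubes $\tau\in\PP_\rho$. So \eqref{cubes} gives $M_0(R)\lesssim R^{-\e}$. Lemmas \ref{BG} and \ref{null}, used $d$ times, now give $\|f\|_p=M_d(1/\delta)\lesssim\delta^a$ for some $a=a(d,\e)>0$. Since $g$ was arbitrary,
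\begin{equation}\label{a}
\K(\R^d)\lesssim\delta^a .
\end{equation}

Now let $Q\in\Q_d$ be arbitrary. By Lemma \ref{slab}, there is $\eta>0$ such that the conclusion holds whenever $\delta_0\le\eta$ and $Q$ has an eigenvalue of modulus at most $\eta$. Otherwise, pass to an orthonormal eigenbasis and multiply each coordinate by the square root of the modulus of its eigenvalue. This turns $Q$ into \eqref{Q0}, maps the unit ball into itself and preserves flatness. The inverse map enlarges diameters by a factor of at most $\eta^{-1/2}$. Hence \eqref{a} gives $\K(\R^d)\lesssim\eta^{-\sigma/2}\delta_0^a$, which is at most $c$ for small $\delta_0$. This proves Proposition \ref{gain}, and with it Theorem \ref{thm3}.\qed

\subsection{The proof of Theorem \ref{thm1}}

Let $2\le p\le\frac{2(d+1)}{d-1}$ and $b=(3\sqrt d\,NT)^{-1}$. Let $m$ be the indicator function of the disjoint union of the sets
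$$\{|\xi-k|\le b,\ |\lambda-Q(k)|\le1/T\},\qquad k\in\Lambda .$$
Each of them has the same measure $v\simeq b^d/T$. On their union $|\xi|\le2\sqrt d\,N$ and $|\lambda-Q(\xi)|\le2/T$. After parabolic rescaling, Theorem \ref{thm3} applies with $\delta\simeq(N^2T)^{-1}$. It gives
$$\K(\R^d)\lesssim(NT)^\e\sup_{M\ge T^{-1/2}}\ \sup_F\ (N/M)^\sigma\K(F),$$
where $F$ is $2/T$-flat and $\diam F\le M$.

Let $\Lambda_F$ be the set of points of $\Lambda$ within $b$ of $F$. By the inequalities of Hausdorff--Young and H\"older, $\K(F)\le(v\,\#\Lambda_F)^\gamma$. The set $\Lambda_F$ is $O(1/T)$-flat and has diameter at most $M+1$. By Lemma \ref{john}, $\#\Lambda_F\lesssim A_M$, where $A_M$ is the largest cardinality of a $T^{-1}$-flat subset of $\Lambda$ of diameter at most $M+1$.

Let $u$ be the sum in \eqref{str}, and put $G=u(x,t)\chi_1(bx)\chi_2(t/T)$. Here $\chi_1,\chi_2$ are Schwartz functions with Fourier support in the unit ball and modulus at least one on the unit ball. Then $G=m(D)G$ and $\|G\|_2\simeq v^{-1/2}\|a\|_{\ell^2}$. By periodicity in $x$, the left side of \eqref{str} is $O(v^{1/p}\|G\|_p)$. Therefore
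\begin{equation}\label{upper}
S_p(\Lambda,T)\lesssim(NT)^\e\sup_{M\ge T^{-1/2}}(N/M)^\sigma A_M^\gamma .
\end{equation}
For $\sigma=0$ this is the upper bound of Theorem \ref{thm1}.

We prove the lower bound for all $2\le p\le4$. Put $A=A(N,T)$. By Lemma \ref{john} there is a $(100T)^{-1}$-flat set $E\subset\Lambda_N$ with $\#E\simeq A$. Take $a=\mathbf 1_E$. If $k_1+k_2=k_3+k_4$ in $E$, then
$$|Q(k_1)+Q(k_2)-Q(k_3)-Q(k_4)|=\tfrac12|Q(k_1-k_2)-Q(k_3-k_4)|\le(100T)^{-1}.$$
So for $0\le t\le T$, the integral $\int|u|^4dx$ is at least half the number of such quadruples. That number is at least $(\#E)^4/\#(E+E)$.

The set $E+E\subset2\conv E$ is $T^{-1}$-flat, and it is covered by $O(1)$ integer translates of $\Lambda_N$. Hence $\#(E+E)\lesssim A$ and $\int|u|^4dx\gtrsim A^3$. Since $|u|\le A$, we get $\int|u|^pdx\gtrsim A^{p-1}$. Thus
\begin{equation}\label{lower}
S_p(N,T)\gtrsim A(N,T)^\gamma\qquad(2\le p\le4).
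\end{equation}
This completes the proof.\qed

\subsection{The proof of Theorem \ref{thm2}}

\begin{lem}\label{dio}
For almost every Lorentzian $Q\in\Q_d$, and for almost every diagonal one, the following holds. If $M,T\ge1$ and $E\subset\Z^d$ is $T^{-1}$-flat with $\diam E\le M$, then
$$\#E\lesssim_{Q,\e}1+M^\e(M^{d-2}/T)^{1/d}.$$
\end{lem}

\begin{proof}
We may restrict to forms whose eigenvalues have modulus at least some $c_0>0$. Every $j$-dimensional subspace $V$ then contains a $(j-1)$-dimensional subspace $V_+$ on which $Q(\xi)\ge c_0|\xi|^2$. So $|\det Q|_V|$ is at least $c_0^{j-1}$ times the smallest modulus of an eigenvalue of $Q|_V$.

Adding $s|\xi|^2$ to $Q$ shifts these eigenvalues by $s$, and keeps a diagonal form diagonal. By Fubini's theorem, in either family the set of forms with $|\det Q|_V|\le\eta$ has measure $O(\eta)$, uniformly in $V$.

For a rational subspace $V$, let $H(V)$ be the covolume of $V\cap\Z^d$ in $V$. By Schmidt's theorem \cite{S}, $O(H^d)$ rational subspaces have $H(V)\le H$. The Borel--Cantelli lemma shows that, for almost every $Q$,
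$$|\det Q|_V|\gtrsim_{Q,\e}H(V)^{-d-\e}\qquad\text{for all rational }V\ne\{0\}.$$

Let $\#E\ge2$. Translate $E$ so that $0\in E$, and let $V$ be its span, $j=\dim V$ and $H=H(V)$. Write $v$ for the $j$-dimensional volume of $\conv E$. A triangulation of $\conv E$ with vertex set $E$ gives $\#E\lesssim v/H$. Lemma \ref{john} gives $v^2|\det Q|_V|\lesssim T^{-j}$. The slices of $\conv E$ parallel to $V_+$ have diameter $O(T^{-1/2})$, so $v\lesssim M$. Consequently
$$(\#E)^2\lesssim T^{-1}H^{d-2+\e},\qquad H\lesssim M/\#E .$$
Eliminating $H$ gives $(\#E)^d\lesssim T^{-1}M^{d-2+\e}$.
\end{proof}

Lemma \ref{dio} and Theorem \ref{thm1} give the upper bound in \eqref{gen2}. For $T=1$ and $p\le\frac{2(d+1)}{d-1}$, \eqref{upper} gives
$$S_p(N,1)\lesssim N^\e\max_{1\le M\le N}(N/M)^\sigma M^{\frac{d-2}d\gamma}\le N^\e\bigl(N^\sigma+N^{\frac{d-2}d\gamma}\bigr).$$
At $p=\frac{2(d+1)}{d-1}$ we have $\sigma=\gamma$, so the first term dominates. Interpolation with $S_\infty(N,1)\lesssim N^{d/2}$ covers all larger $p$.

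We turn to the lower bounds. We have $S_p\ge1$. Taking $a=\mathbf 1_{\Lambda_N}$ and integrating over $|x|\ll N^{-1}$, $t\ll N^{-2}$ gives $S_p(N,1)\gtrsim N^\sigma$. This suffices if $d=2$, and also if $p>4$.

Let $d\ge3$ and $p\le4$. Athreya and Margulis \cite{AM} proved the following for almost every indefinite form and every $\e>0$: for all large $X$ there is a nonzero $k\in\Z^d$ with $|k|\le X$ and $|Q(k)|\le X^{2-d+\e}$. Put $\ell=N^{-\e}(N^{d-2}/T)^{1/d}$. We may assume that $N$ is large and $\ell\ge1$. Take $X=N/\ell\ge N^{2/d}$. Then
$$\ell^2|Q(k)|\le\ell^dN^{2-d+\e}\le1/T,$$
so $\{jk:0\le j\le\ell\}$ is a $T^{-1}$-flat subset of $\Lambda_N$. Now \eqref{lower} finishes the proof.\qed

\section{Proof of Lemma \ref{null}}

Here $Q=|\xi'|^2-\xi_d^2$, and we may assume that $R$ is large. Fix a dyadic $\rho$ with $R^{-1/2}\le\rho<2R^{-1/2}$, and put $\mathcal L=\log(1/\rho)$.

\subsection{A counting lemma}

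Let $V=V(u,b)$. Write $\xi'=su+v$ with $v\perp u$, and put $b'=Q(\xi,(u,1))=s-\xi_d$. Then
\begin{equation}\label{cyl}
Q(\xi)=|v|^2+2sb'-b'^2 .
\end{equation}
Let $\mathcal E(V)$ be the set of cubes of $\PP_\rho$ within distance $\rho$ of $V$. Fix a grid of side $\rho$ in $u^\perp$, and sort these cubes by the grid cell that contains the $v$-coordinate of their centre. We call the classes the \emph{rows} of $V$. Each row lies within $O(\rho)$ of a line with direction $(u,1)$. For $E\subset\PP_\rho$ put
$$I_V(E)=\sum_{L\text{ row of }V}\#(E\cap L)^2 .$$
Since $Q((u,1),(\tilde u,1))=-\frac12|u-\tilde u|^2$, we have the following transversality property for $\theta\le1$:
\begin{equation}\label{trans}
\text{if }|u-\tilde u|\ge\theta,\text{ each row of }V(u,b)\text{ contains }O(\theta^{-2})\text{ cubes of }\mathcal E(V(\tilde u,\tilde b)).
\end{equation}

\begin{lem}\label{count}
Let $E\subset\PP_\rho$, $\#E\le X$ and $\rho\le\theta\le1$. Then $E$ can be partitioned into $O(\mathcal L^2)$ sets $E'$ with the following property. There are disjoint subsets $U_\alpha\subset E'$, each lying in a slab of width $O(\theta)$, such that for every null hyperplane $V$ one can delete $O(1)$ of the $U_\alpha$ from $E'$ and leave a set $E''$ with
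$$I_V(E'')\lesssim\theta^{-4}\mathcal LX .$$
\end{lem}

\begin{proof}
Let $n,\mu\ge1$ be dyadic. Call $G\subset E$ a \emph{bundle of type $(n,\mu)$} if
$$\mu\le\#G<2\mu,\qquad n\,\#G\ge X,$$
and if, for some null hyperplane $V$, we have $G\subset\mathcal E(V)$ and each row of $V$ that meets $G$ contains between $n$ and $2n$ of its cubes. Remove bundles from $E$ one at a time, until the remaining set $E_0$ contains none.

Fix $V$ and $n$. The rows that contain between $n$ and $2n$ cubes of $E_0$ contain fewer than $X/n$ of them in total. Summing over $n$ gives $I_V(E_0)\lesssim\mathcal LX$. So $E_0$ has the required property, with no sets $U_\alpha$.

There are $O(\mathcal L^2)$ types. Let $G_1,\dots,G_J$ be the removed bundles of one type $(n,\mu)$, with hyperplanes $V(u_i,b_i)$, and let $E'$ be their union. The bundles are disjoint, so
\begin{equation}\label{J}
J\le X/\mu,\qquad 1/n\le2\mu/X .
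\end{equation}
Cut the parameter space into cells $\alpha$ by a cubic grid of side $\theta$. Let $U_\alpha$ be the union of the $G_i$ with $(u_i,b_i)\in\alpha$. It lies in a slab of width $O(\theta)$.

Now let $V=V(u,b)$. If $G_i$ meets $\mathcal E(V)$ and $|u-u_i|<\theta$, then $|b-b_i|\lesssim\theta$. All such bundles lie in $O(1)$ of the sets $U_\alpha$, and we delete these sets. Every remaining bundle that meets $\mathcal E(V)$ has $|u-u_i|\ge\theta$.

We use \eqref{trans} twice. First, each row of $V$ contains $O(\theta^{-2}J)$ cubes of $E''$. Second, $G_i$ occupies at most $2\mu/n$ rows of its own hyperplane, so $E''$ has $O(\theta^{-2}J\mu/n)$ cubes in $\mathcal E(V)$. By \eqref{J},
$$I_V(E'')\lesssim\theta^{-4}J^2\frac\mu n\lesssim\theta^{-4}\frac{X^2}{\mu^2}\cdot\frac{\mu^2}X=\theta^{-4}X .\qedhere$$
\end{proof}

\subsection{The estimation of $M_*(R)$}

Let $(T_\omega,V_\omega)$ be an $R$-localization by null hyperplanes. By (b) and (c), $T_\omega f_\tau=0$ unless $\tau\in\mathcal E(V_\omega)$.

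By \eqref{cyl}, on the spectrum of $T_\omega f_\tau$ the variable $\lambda$ is within $O(\rho^2)$ of $|v|^2$ plus an affine function of $\xi$ that depends only on $\omega$. So \eqref{dec} applies in the $d-2$ variables $v$, and decouples the rows. The exponent is allowed because $\frac{2(d+1)}{d-1}<\frac{2d}{d-2}$. For $d=2$ there is only one row. Inside each row we use \eqref{triv}. For any $E''\subset\PP_\rho$, with $n_L=\#(E''\cap L)$, H\"older's inequality gives
\begin{align}
\|T_\omega f_{E''}\|_p&\lesssim\rho^{-\e/2}\Bigl(\sum_Ln_L^{4\gamma}\Bigl(\sum_{\tau\in E''\cap L}\|T_\omega f_\tau\|_p^p\Bigr)^{2/p}\Bigr)^{1/2}\notag\\
&\le\rho^{-\e/2}I_{V_\omega}(E'')^\gamma\Bigl(\sum_{\tau\in E''}\|T_\omega f_\tau\|_p^p\Bigr)^{1/p}.\label{rows}
\end{align}

Sort the cubes of $\PP_\rho$ by the dyadic size of $\nu(\tau)$, putting all those with $\nu(\tau)\le\rho^d$ in one class. This gives $O(\mathcal L)$ classes $E$. For each there is a number $X$ with $\#E\le X$ and $\nu(\tau)\lesssim1/X$ on $E$. By \eqref{cube},
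\begin{equation}\label{class}
\Bigl(\sum_{\tau\in E}\|f_\tau\|_p^p\Bigr)^{1/p}\lesssim\rho^{2\e}X^{-\gamma}.
\end{equation}

Apply Lemma \ref{count} with $\theta=\rho^{\e/2}$, and fix one of the sets $E'$. For each $\omega$, the function $T_\omega f_{E'}$ is the sum of $O(1)$ terms $T_\omega f_{U_\alpha}$ and one term $T_\omega f_{E''(\omega)}$.

For the terms of the first kind, (a) and Lemma \ref{slab} give
$$\sum_\omega\sum_\alpha\|T_\omega f_{U_\alpha}\|_p^p\le\sum_\alpha\|f_{U_\alpha}\|_p^p\lesssim\theta^{p\e/2}\sum_\alpha\nu(U_\alpha)^{p/2}\le\theta^{p\e/2},$$
because the $U_\alpha$ are disjoint. For the second kind, \eqref{rows}, (a) and \eqref{class} give
$$\Bigl(\sum_\omega\|T_\omega f_{E''(\omega)}\|_p^p\Bigr)^{1/p}\lesssim\rho^{-\e/2}(\theta^{-4}\mathcal LX)^\gamma\rho^{2\e}X^{-\gamma}\le\mathcal L\rho^{\e/2},$$
since $\gamma\le\frac12$. There are $O(\mathcal L^3)$ sets $E'$ in all. Hence $M_*(R)\lesssim\mathcal L^4\rho^{\e^2/4}\lesssim R^{-\e^2/10}$.\qed

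\section{Proof of Lemma \ref{BG}}

Let $J$ be an integer, to be chosen in terms of $d$ and $\e$. We may assume that $R$ is large. Let $K$ be the largest dyadic number with $K^{2^{J+1}}\le R$, and put
$$\rho_j=K^{-2^j}\quad(0\le j\le J).$$
Thus $\delta\le1/R\le\rho_J^2$.

\subsection{An auxiliary lemma}

In this subsection all functions are defined on $\R^{d+1}$. Put
$$w_r(z)=r^{-d-1}(1+|z|/r)^{-d-2},\qquad[F]_{q,r}=(|F|^q*w_r)^{1/q}.$$
We use four standard facts.
\begin{itemize}
\item $[F]_{q,r}(z)\lesssim(1+|z-z'|/r)^{d+2}[F]_{q,r}(z')$.
\item $w_r*w_{r'}\lesssim w_{r'}$ for $r\le r'$.
\item $|F|\lesssim[F]_{2,r}$ if the spectrum of $F$ has diameter $O(1/r)$.
\item $[\sum F_\alpha]_{2,r}^2\lesssim\sum[F_\alpha]_{2,r}^2$ if the spectra lie in boundedly overlapping balls of radius $\simeq1/r$.
\end{itemize}
For the last one, replace $w_r$ by a comparable function with Fourier support in a ball of radius $1/r$.

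Let $V$ be a $k$-dimensional affine subspace such that all eigenvalues of $Q|_V$ have modulus at least $1/K$. Let $F_\tau\in L^p$ be given for $\tau\in\PP_{\rho_J}$, and define $F_\tau$ for larger dyadic cubes by summation. Assume that on the spectrum of $F_\tau$
$$\dist(\xi,\tau)\le\rho_J^2,\qquad\dist(\xi,V)\le\rho_J^2,\qquad|\lambda-Q(\xi)|\lesssim\rho_J^2 .$$
If $F_\tau\ne0$, fix $\xi_\tau\in V$ within $2\rho_J^2$ of $\tau$. Put
$$D_j=\Bigl(\sum_{\tau\in\PP_{\rho_j}}\|F_\tau\|_p^2\Bigr)^{1/2}.$$
Call $\tau_0,\dots,\tau_k\in\PP_{1/K}$ \emph{transversal} if every simplex with vertices $\xi_i\in V$, $\dist(\xi_i,\tau_i)\le1/K$, has $k$-dimensional volume $\gtrsim K^{-k}$.

\begin{lem}\label{multi}
For transversal cubes,
$$\Bigl\|\prod_{i=0}^k[F_{\tau_i}]_{2,K}^{1/(k+1)}\Bigr\|_p\lesssim K^2D_J^{2^{-J}}\prod_{j=0}^{J-1}\bigl(\rho_j^{-\sigma}D_j\bigr)^{2^{-j-1}}.$$
\end{lem}

\begin{proof}
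Write $n=k+1$ and
$$A_j=\Bigl\|\prod_{i=0}^k\Bigl(\sum_{\tau\in\PP_{\rho_j},\,\tau\subset\tau_i}[F_\tau]_{2,1/\rho_j}^2\Bigr)^{1/(2n)}\Bigr\|_p .$$
The left side of the lemma is $A_0$. By H\"older's and Minkowski's inequalities, $A_J\lesssim D_J$. So it suffices to show, for $j<J$, that
\begin{equation}\label{step}
A_j\lesssim K\rho_j^{-\sigma/2}D_j^{1/2}A_{j+1}^{1/2}.
\end{equation}
Put $r=1/\rho_j$ and $s=\frac{4p}{p+2}$, so that $\frac1s=\frac14+\frac1{2p}$. Below, $\tau$ runs over the cubes of $\PP_{\rho_j}$ with $F_\tau\ne0$.

$\bullet$ \textbf{Local constancy.} Let $\pi$ be the orthogonal projection onto the directions of $V$. The spectrum of $F_\tau$ lies in a translate of a bounded dilate of the dual of
$$\mathcal T_\tau=\{(x,t):\ |\pi(x+t\nabla Q(\xi_\tau))|\le r,\ |x-\pi x|\le r^2,\ |t|\le r^2\}.$$
Let $W_\tau$ be an $L^1$-normalized weight adapted to $\mathcal T_\tau$ that decays with the power $-3d-6$, and put $H_\tau=|F_\tau|^s*W_\tau*w_r$. Then
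$$[F_\tau]_{s,r}^s\lesssim H_\tau,\qquad H_\tau*w_{r^2}\lesssim[F_\tau]_{s,r^2}^s,$$
and $H_\tau$ is comparable to a constant on each translate of $\mathcal T_\tau$.

Fix a cube $B$ of side $r^2$, and let $b_\tau>0$ be the value of $[F_\tau]_{s,r^2}$ at its centre. Since $|\mathcal T_\tau|\simeq r^{-k}|B|$, on $B$ we have
$$[F_\tau]_{s,r}^s\lesssim\sum_{\mathcal T}h_{\mathcal T}\mathbf 1_{\mathcal T},\qquad\sum_{\mathcal T}h_{\mathcal T}\lesssim r^kb_\tau^s,$$
where $\mathcal T$ runs over finitely many translates of $\mathcal T_\tau$.

$\bullet$ \textbf{The Kakeya step.} Put
$$G_i=\sum_{\tau\subset\tau_i}b_\tau^{2-s}[F_\tau]_{s,r}^s,\qquad\Sigma_i=\sum_{\tau\subset\tau_i}b_\tau^2 .$$
By H\"older's inequality,
\begin{equation}\label{hold}
\sum_{\tau\subset\tau_i}[F_\tau]_{2,r}^2\lesssim G_i^{2/s}\Sigma_i^{1-2/s}.
\end{equation}
On $B$, $G_i$ is dominated by a sum of indicator functions of sets $\mathcal T$ with total weight $O(r^k\Sigma_i)$. In particular $G_i\lesssim r^k\Sigma_i$ there.

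For fixed $x-\pi x$, the sets $\mathcal T$ are contained in tubes of radius $r$ in $\R^{k+1}$, with directions $(-\pi\nabla Q(\xi_\tau),1)$. The determinant of $k+1$ such directions is a constant times $\det Q|_V$ times the volume of the simplex with vertices $\xi_\tau$. By transversality, it is $\gtrsim K^{-2k}$ in modulus. So \eqref{kak} gives
$$\frac1{|B|}\int_B\prod_iG_i^{1/k}\lesssim K^2\prod_i\Sigma_i^{1/k}.$$

Let $q=p/s=\frac{p+2}4$. If $q\le n/k$ we use H\"older's inequality. If $q>n/k$ we use $G_i\lesssim r^k\Sigma_i$ for the excess power. This costs $r^{kq-n}$, and
$$kq-n=\frac p2\Bigl(\frac k2-\frac{k+2}p\Bigr)\le\frac{p\sigma}2 .$$
In either case the average of $\prod_iG_i^{q/n}$ over $B$ is $O(K^2r^{p\sigma/2}\prod_i\Sigma_i^{q/n})$. Combining this with \eqref{hold} and summing over a tiling by cubes $B$, we obtain
$$A_j^p\lesssim K^2r^{p\sigma/2}\int\prod_i\Bigl(\sum_{\tau\subset\tau_i}[F_\tau]_{s,r^2}^2\Bigr)^{p/(2n)}.$$

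$\bullet$ \textbf{Orthogonality.} We have $[F_\tau]_{s,r^2}^2\le[F_\tau]_{2,r^2}[F_\tau]_{p,r^2}$. Since $r^{-2}=\rho_{j+1}$, we also have
$$[F_\tau]_{2,r^2}^2\lesssim\sum_{\tau'\in\PP_{\rho_{j+1}},\,\tau'\subset\tau}[F_{\tau'}]_{2,r^2}^2 .$$
Apply the Cauchy--Schwarz inequality in $\tau$ and then in the integral, and apply Minkowski's inequality to the $L^p$ factor. The last integral is then $O(A_{j+1}^{p/2}D_j^{p/2})$. This proves \eqref{step}.
\end{proof}

\subsection{The classification and the end of the proof}

Let $(T_\omega,V_\omega)$ be an $R$-localization with $\dim V_\omega=k$. We divide $\sum_\omega\|T_\omega f\|_p^p$ into three parts.

$\bullet$ \textbf{Degenerate subspaces.} Suppose that $Q|_{V_\omega}$ has an eigenvalue of modulus less than $1/K$, with unit eigenvector $v$. Then $|Q(v)|<1/K$, so one of $\pm\sqrt2\,v$ is within $O(1/K)$ of a null vector $(u,1)$. Hence $Q(\xi,(u,1))$ varies by $O(1/K)$ on the part of $V_\omega$ where $|\xi|\le3$. So this part lies within $O(1/K)$ of a null hyperplane. These indices $\omega$ therefore form a $cK$-localization by null hyperplanes, for some $c=c(d)>0$. Their contribution is at most $M_*(cK)^p$.

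For each remaining $\omega$, fix $y\in\R^l$ and put $V=V_\omega$, $F=T_\omega f(\cdot,y)$ and $F_\tau=T_\omega f_\tau(\cdot,y)$. For almost every $y$, these satisfy the assumptions of the previous subsection. Write $D_j(\omega,y)$ for the corresponding sums. By Minkowski's inequality and \eqref{cubes},
\begin{equation}\label{Dj}
\Bigl(\sum_\omega\int D_j(\omega,y)^p\,dy\Bigr)^{1/p}\lesssim\rho_j^{\sigma+2\e}.
\end{equation}

Tile $\R^{d+1}$ by cubes $B$ of side $K$. Let $\chi_B$ be translates of one Schwartz function adapted to this scale, with $|\chi_B|\ge1$ on $B$ and with Fourier support in the ball of radius $1/K$. Then $\sum_B|\chi_B|^p\simeq1$. For $\tau\in\PP_{1/K}$ put
$$c_\tau=\|\chi_BF_\tau\|_p,\qquad c^*=\max_\tau c_\tau .$$
We may assume $c^*>0$. Call $\tau$ \emph{significant} if $c_\tau\ge K^{-d}c^*$. Let $\Gamma\subset V$ be the convex hull of the points $\xi_\tau$ with $\tau$ significant. Let $C_1=C_1(d)$ be a large constant.

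$\bullet$ \textbf{Narrow cubes.} Suppose that the width of $\Gamma$ in $V$ is at most $C_1/K$. Then the significant cubes lie within $O(1/K)$ of a $(k-1)$-dimensional affine subspace $V'\subset V$. We choose $V'$ as a function of $\omega$ and of the set of significant cubes, so there are finitely many choices for each $\omega$.

Let $P_{V'}$ be a smooth multiplier in $\xi$, adapted to an $O(1/K)$-neighbourhood of $V'$, and equal to one on the spectrum of $\chi_BF_\tau$ for all significant $\tau$. Its norm on $L^p$ is $O(1)$. The other cubes satisfy $\sum c_\tau\lesssim c^*$, so
$$\|\chi_BF\|_p\le\|P_{V'}(\chi_BF)\|_p+O(c^*).$$
We have $\sum_B(c^*)^p\lesssim D_0^p$. By \eqref{Dj}, the error terms contribute $O(K^{-2\e p})$.

Let $Y(\omega,B,V')$ be the set of $y$ for which $B$ is narrow and $V'$ is chosen. Consider the maps
$$G\longmapsto\mathbf 1_{Y(\omega,B,V')}(y)\,P_{V'}(\chi_BT_\omega G),$$
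indexed by $(\omega,B,V')$. After multiplication by a small constant, they satisfy (a), (b) and (c), with $cK$ in place of $R$ and with the subspaces $V'$. Hence the main terms contribute $O(M_{k-1}(cK)^p)$.

$\bullet$ \textbf{Broad cubes.} Suppose that the width of $\Gamma$ exceeds $C_1/K$. Take a simplex of maximal volume with vertices among the significant points $\xi_\tau$. Its dilate by $k+2$ about its centroid contains $\Gamma$, so its width is at least $C_1/((k+2)K)$. If $C_1$ is large, the width remains at least $1/K$ when the vertices are moved by $(2+\sqrt d)/K$. So the corresponding cubes $\tau_0,\dots,\tau_k$ are transversal, and
$$\|\chi_BF\|_p\lesssim K^dc^*\le K^{2d}\prod_{i=0}^kc_{\tau_i}^{1/(k+1)}.$$
Moreover $c_\tau\lesssim|B|^{1/p}[F_\tau]_{2,K}(z)$ for every $z\in B$.

Sum over the broad cubes $B$ and over the $O(K^{d(k+1)})$ transversal tuples, and apply Lemma \ref{multi}. Then integrate in $y$ and sum over $\omega$, using H\"older's inequality and \eqref{Dj}. The $p$-th root of the broad contribution is at most a constant times
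$$K^C\prod_{j=0}^{J-1}\rho_j^{2\e\cdot2^{-j-1}}=K^{C-\e J}.$$
Here $C$ depends only on $d$, and we choose $J\ge(C+1)/\e$.

The three parts together give
$$M_k(R)\lesssim K^{-\e}+M_{k-1}(cK)+M_*(cK).$$
For large $R$ we have $cK\ge R^\beta$ with $\beta=2^{-J-2}$. This proves Lemma \ref{BG}.\qed

\end{document}
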